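\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mfm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\be}{{\bf e}}
\newcommand{\Mon}{{\sf Mon}}
\newcommand{\PD}{{\rm PD}}
\newcommand{\lra}{\leftrightarrow}

\newtheorem{thm}{Theorem}
\newtheorem{Thm}[thm]{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}

\title{Double dimers and the Poisson-Dirichlet law\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent perfect matchings of a graph, drawn on top of each other, form a family of disjoint loops. On a large torus of dimension $d\geq 3$, some of these loops visit a positive fraction of the vertices, and their lengths are predicted to follow a Poisson-Dirichlet law.

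We prove this prediction, with parameter $1$, for uniform matchings of the cubic lattice in every dimension $d\geq 3$. We also show that loops of intermediate length carry no mass; describe how the long loops are interwoven at the lattice scale; and identify the large distance limit of the monomer correlator in terms of the density of infinite paths.

The main step is a theorem of de Finetti type: every translation invariant labelling of the infinite paths is conditionally i.i.d. Its proof combines an infrared bound, an entropy argument, and a surgery which brings many infinite paths to a box where they can be reconnected at will.
\end{abstract}

\tableofcontents

\section{Introduction}

A dimer configuration on a graph is a perfect matching of its vertices. When two independent configurations are superimposed, the graph is covered by disjoint loops and doubled edges; this is the double-dimer model.

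For planar bipartite graphs, both models can be analysed through Kasteleyn's determinant and discrete complex analysis. The height function converges to a free field (\cite{Ken_GFF}), which is compactified on a torus (\cite{Dub}), and topological observables of the loops have conformally invariant limits (\cite{Ken_double,Dub_double}). In \cite{Dub}, Dub\'edat proves the conjecture of Fisher and Stephenson (\cite{FS}) that two monomers at distance $r$ have correlation of order $r^{-1/2}$. The probability that two edges lie on the same loop is twice a product of two such correlations, so that it decays like $1/r$.

In dimension $d\geq 3$ there is no determinantal formula, and the behaviour is different. The monomer correlator does not decay: this was predicted in \cite{HKMS}, and reflection positivity arguments were given by Salmhofer and Seiler for $d\geq 4$ (\cite{SS}) and by Taggi for $d\geq 3$ (\cite{Tag}). Quitmann and Taggi deduce in \cite{QT} that a loop of the double-dimer model on a torus can visit a positive fraction of the vertices; see \cite{KTW} for more general weights.

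The joint law of the lengths of these macroscopic loops is expected to be universal. For a wide class of loop models in dimension at least three, it is conjectured to be a Poisson-Dirichlet law, whose parameter depends only on the loop weight and on the allowed reconnections (\cite{GUW,GLU,NCSOS}). Such a law has been established on the complete graph (\cite{Sch}), and for the random permutations of the ideal Bose gas and its variants (\cite{BU,EP}), where the spatial structure can be integrated out. We are not aware of an earlier proof for a model of mutually avoiding nearest neighbour loops in dimension three. The difficulty is that one must show that two long loops meet, at the lattice scale, as often as they would if they were independent.

We prove the conjecture for the double-dimer model in all dimensions $d\geq 3$ (Theorem \ref{Thm:PD}). There are two parts to the argument.

The first takes place in infinite volume, where the long loops are seen as infinitely many bi-infinite paths. We show that any translation invariant way of labelling these paths is a mixture of i.i.d. labellings (Theorem \ref{Thm:labels}). It follows that $k$ paths which pass through a given box behave like $k$ independent samples of the macroscopic loops, each loop being chosen with probability proportional to its length.

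The second is an exact computation. With positive probability, $k$ paths pass through a box in which their $2k$ legs can be paired in all possible ways. At such a box the paths are grouped into loops like the cycles of a uniform permutation of $k$ objects. Comparing the two descriptions as $k\to\infty$ identifies the law of the lengths.

Several ideas are borrowed from earlier work. The infrared bound goes back to \cite{FSS}, and to \cite{SS} for dimers; we prove it with an improved constant, which gives a short proof of long range order for $d=3$. Comparing two measures by swapping infinite components is due to Sheffield (\cite{She}). It was adapted to three-dimensional dimers by Chandgotia, Sheffield and Wolfram (\cite{CSW}), and Lemma \ref{Lem:repair} is a relative of their patching theorem. Proposition \ref{Prop:indist} is a form of indistinguishability in the sense of Lyons and Schramm (\cite{LS}), and the entropy argument of Lemma \ref{Lem:modif} is that of Lanford and Ruelle (\cite{LR}).

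Section 2 fixes notation and states the results. Estimates on monomer correlators are collected in Section 3. Section 4 contains the surgery, which is deterministic. Infinite paths and their labellings are studied in Section 5, and the loops on the torus in Section 6.

\section{Background and overview}

\subsection{Dimers and double dimers}

Throughout, $d\geq 3$, $L\geq 4$ is even, $\T_L=(\Z/L\Z)^d$ and $V=L^d$. The coordinate vectors are $\be_1,\dots,\be_d$, and $B_n=\{-n,\dots,n\}^d$. We set $q_x=(-1)^{x_1+\cdots+x_d}$; a vertex is black (or even) if $q_x=1$, and white (or odd) otherwise. A {\em matching} is a set of disjoint edges, called dimers, and the vertices it does not cover are {\em monomers}. If ${\mc Z}(\Xi)$ is the number of perfect matchings of a graph $\Xi$, the {\em monomer correlator} is
$$\Mon_L(x)=\frac{{\mc Z}(\T_L\setminus\{0,x\})}{{\mc Z}(\T_L)}.$$
It vanishes when $x$ is even.

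A {\em 2-factor} is a function $\omega$ from the edges to $\{0,1,2\}$ which sums to $2$ around each vertex. Its components are doubled edges, {\em loops} (cycles of length at least $4$) and, in $\Z^d$, bi-infinite simple paths, which we call {\em lines}. We write $x\lra y$ if $x,y$ belong to the same loop or line.

The sum $\omega=\mfm+\mfm'$ of two perfect matchings is a 2-factor. Direct the edges of $\mfm$ from black to white and those of $\mfm'$ from white to black. Then the decompositions of a given $\omega$ correspond to the choices of an {\em orientation} for each loop and each line. In particular, if $\mfm,\mfm'$ are independent uniform perfect matchings of $\T_L$, the law $\P_L$ of their sum satisfies
\begin{equation}\label{eq:weight}
\P_L(\omega)\propto 2^{\#\{\textrm{loops of }\omega\}}.
\end{equation}
We list the loops as $\ell_1,\ell_2,\dots$ by decreasing length, breaking ties uniformly at random, and set $X_i=|\ell_i|/V$ (with $X_i=0$ if there are fewer than $i$ loops).

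\subsection{The Poisson-Dirichlet law}

Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. The law $\PD(1)$ is that of the decreasing rearrangement of
$$U_1,\quad (1-U_1)U_2,\quad (1-U_1)(1-U_2)U_3,\quad\dots$$
These numbers add up to $1$, and the sum of their squares has mean $\frac12$. The ordered cycle lengths of a uniform permutation of $k$ objects, divided by $k$, converge in law to $\PD(1)$ as $k\to\infty$ (see e.g. \cite{ABT}). Nonincreasing nonnegative sequences with sum at most a given constant form a compact subset of $\ell^2$, on which convergence in norm and coordinatewise convergence agree.

\subsection{Main results}

We prove the following statements, for every $d\geq 3$, as $L\to\infty$ through even integers.
\begin{itemize}
\item Infinite volume limit (Corollary \ref{Cor:limit}).\\
The uniform perfect matching of $\T_L$ converges locally in law to a weakly mixing measure $\mu$. For two independent samples of $\mu$, the origin lies on a line with probability $\theta=\theta(d)>0$.
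\item Lengths of the loops (Theorem \ref{Thm:PD}).\\
We have the convergence in law
$$\left(\frac{|\ell_1|}{\theta L^d},\frac{|\ell_2|}{\theta L^d},\dots\right)\longrightarrow\PD(1).$$
Loops whose length is large but $o(L^d)$ cover a vanishing fraction of the torus.
\item Position of the loops (Theorem \ref{Thm:PD}).\\
In the limit, the configuration seen near a point is independent of the $X_i$'s. Given both, the lines belong to $\ell_1,\ell_2,\dots$ independently of each other, with probabilities $X_1/\theta,X_2/\theta,\dots$
\item Monomer correlations (Proposition \ref{Prop:LRO} and Theorem \ref{Thm:PD}).\\
For each $\eta>0$, the number of odd $x\in\T_L$ with $|\Mon_L(x)-\frac{\theta}{2d}|>\eta$ stays bounded.
\end{itemize}
The arguments are qualitative and give no rate of convergence.

\section{Monomer correlators}\label{sec:mono}

We need two facts: on the torus, $\P_L(0\lra x)$ is nearly independent of $x$; and in infinite volume, each line has density zero. The first comes from an infrared bound for perfect matchings, and the second from the same bound in the presence of a few monomers.

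\subsection{Path representations}

For $z\geq 0$, give a matching of $\T_L$ the weight $z^{\#\textrm{monomers}}$, and let ${\mc Z}_z$ be the total weight. Take commuting variables $(\sigma_x)_{x\in\T_L}$ with $\sigma_x^2=0$, write $\sigma_S=\prod_{x\in S}\sigma_x$, and let $[F]$ be the coefficient of $\sigma_{\T_L}$ in a polynomial $F$. Set
$$\langle F\rangle={\mc Z}_z^{-1}\Big[F\prod_x(1+z\sigma_x)\prod_{(xy)}(1+\sigma_x\sigma_y)\Big],$$
where the second product is over edges. Then ${\mc Z}_z\langle\sigma_S\rangle$ is the total weight of the matchings of $\T_L\setminus S$. Define
$$G(y-x)=-q_xq_y\big(\langle\sigma_x\sigma_y\rangle-\langle\sigma_x\rangle\langle\sigma_y\rangle\big),$$
so that $G=\Mon_L$ when $z=0$. The two identities below are known (\cite{HL} and \cite{QT} respectively).

\begin{Lem}\label{Lem:paths}
\begin{enumer}\item[]\end{enumer}
\end{Lem}
\vspace{-2.2em}
{\em
\begin{enumerate}
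\item We have $G(x)=\sum_\gamma\langle\sigma_\gamma\rangle^2$, where the sum is over simple paths from $0$ to $x$. If $z>0$, then $\sum_xG(x)\leq 2z^{-2}$.
\item If $e=(bw)$ and $e'=(b'w')$ are disjoint edges, with $b,b'$ black, then
$$\P_L(e,e'\textrm{ lie on the same loop})=2\,\Mon_L(w'-b)\,\Mon_L(w-b').$$
In particular $\Mon_L\leq 1$.
\end{enumerate}}
\begin{proof}
1. The case $x=0$ is trivial, and by continuity we may assume $z>0$. Take two independent matchings, with monomer indicators $n,n'$. For $x\neq 0$,
$$-q_xz^2G(x)=\tfrac12\E\big((n_0-n_0')(n_x-n_x')\big).$$
The integrand vanishes unless $0$ and $x$ are both endpoints of paths in the symmetric difference. Exchanging the two matchings along the path issued from $0$ preserves the weight, and reverses the sign of the integrand unless this path ends at $x$. A given path $\gamma$ from $0$ to $x$ is a component with probability $2z^2\langle\sigma_\gamma\rangle^2$, and the integrand is then $-q_x$. This proves the formula. These events are disjoint and $z\langle\sigma_0\rangle\leq 1$, whence the bound.

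2. Superimpose a perfect matching of $\T_L\setminus\{b,w'\}$ and one of $\T_L\setminus\{b',w\}$. By parity, the path issued from $b$ ends at $b'$ or $w'$. Adding $e$ and $e'$ thus gives a 2-factor in which they lie on the same loop. A 2-factor with this property has one preimage for each orientation of its other loops, and \eqref{eq:weight} gives the identity. For odd $x$, take $e'=e+x$ disjoint from $e$ to get $2\,\Mon_L(x)^2\leq 1$.
\end{proof}

\subsection{Infrared bound}

For $k\in\frac{2\pi}L\T_L$, set $\hat G(k)=\sum_xG(x)e^{-ik\cdot x}$ and $D(k)=\frac1d\sum_i\cos k_i$.

\begin{Lem}\label{Lem:IR}
Let $p$ be the probability that a given edge is a dimer. For $z\geq 0$ and $k\neq 0$,
$$\hat G(k)\leq\frac{1-2p}{2d(1-D(k))}.$$
\end{Lem}
\begin{proof}
For a real function $h$ on the edges, set
$$\Phi(h)=\Big[\prod_x(1+z\sigma_x)\prod_{e=(xy)}\big((1+\sigma_x\sigma_y)\cos h_e+i(\sigma_x+\sigma_y)\sin h_e\big)\Big].$$
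We claim that $|\Phi(h)|\leq\Phi(0)$. In the factor of an edge, the coefficients of $\sigma_x^\alpha\sigma_y^\beta$, $\alpha,\beta\in\{0,1\}$, form a unitary matrix. Cut the torus into two equal halves along a pair of hyperplanes which bisect edges, and expand the factors of the cut edges. This gives $\Phi(h)=\sum_{\alpha,\beta}A_+(\alpha)U(\alpha,\beta)A_-(\beta)$, where $U$ is a tensor product of unitary matrices and $A_\pm$ depend on one half each. Complex conjugation amounts to changing the sign of $h$. Hence $\|A_\pm\|_2^2=\Phi(h^\pm)$, where $h^\pm$ agrees with $h$ on the corresponding half, is odd under the reflection, and vanishes on the cut edges. Thus
$$|\Phi(h)|^2\leq\Phi(h^+)\Phi(h^-).$$
Among the maximisers of the periodic function $|\Phi|$, take one with the smallest support. If this support contained an edge, we could cut through that edge. Then $h^+,h^-$ would both be maximisers, and one of them would have a smaller support. This proves the claim.

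With $t=\tan h_e$, the factor of $e=(xy)$ equals
$$\cos h_e\cdot e^{it(\sigma_x+\sigma_y)}(1+t^2\sigma_x\sigma_y)(1+\sigma_x\sigma_y).$$
Set $v_x=\sum_{e\ni x}h_e$ and $\sigma(v)=\sum_xv_x\sigma_x$. Since $\langle\sigma_x\sigma_y\rangle=p$ for neighbours,
$$\left|\frac{\Phi(sh)}{\Phi(0)}\right|^2=1+s^2\Big(\langle\sigma(v)\rangle^2-\langle\sigma(v)^2\rangle-(1-2p)\sum_eh_e^2\Big)+O(s^3).$$
Consequently $\sum_{x,y}q_xv_x\,q_yv_y\,G(y-x)\leq(1-2p)\sum_eh_e^2$. Take $h_{(bw)}=\varphi(b)-\varphi(w)$ with $\varphi(x)=\cos(k\cdot x)$. Then $q_xv_x=2d(1-D(k))\varphi(x)$ and $\sum_eh_e^2=2d(1-D(k))\sum_x\varphi(x)^2$, which gives the result.
\end{proof}

We first apply this at $z=0$. Set $\theta_L=\frac{4d}V\sum_x\Mon_L(x)$, so that $\frac{\theta_L}{2d}$ is the average of $\Mon_L$ over odd sites.

\begin{Prop}\label{Prop:LRO}
We have $\liminf_L\theta_L>0$. For each $\eta>0$ there is $N$, independent of $L$, such that
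$$\Big|\Mon_L(x)-\frac{\theta_L}{2d}\ind_{x\textrm{ odd}}\Big|\leq\eta,\qquad\Big|\P_L(0\lra x)-\frac{\theta_L^2}2\Big|\leq\eta$$
for all but at most $N$ sites $x\in\T_L$.
\end{Prop}
\begin{proof}
Here $p=\frac1{2d}$. Let $\underline\pi=(\pi,\dots,\pi)$. Since $\Mon_L$ is supported on odd sites, both $\hat G$ and $D$ change sign under $k\mapsto k+\underline\pi$. By Fourier inversion and Lemma \ref{Lem:IR},
$$1=\sum_{x\sim 0}\Mon_L(x)=\theta_L+\frac2V\sum_{k\neq 0,\,D(k)>0}2dD(k)\hat G(k)\leq\theta_L+\Big(1-\frac1d\Big)\frac2V\sum_{k\neq0}\frac{D(k)_+}{1-D(k)}.$$
Let $\int$ denote the average over $[-\pi,\pi]^d$. Then $r_d=\int\frac D{1-D}$ is the expected number of returns of simple random walk to its starting point, and
$$\int\frac{D_+}{1-D}\leq r_d+\frac12\int|D|\leq r_d+\frac1{2\sqrt{2d}}.$$
Therefore
\begin{equation}\label{eq:LRO}
\liminf_L\theta_L\geq 1-\Big(1-\frac1d\Big)\Big(2r_d+\frac1{\sqrt{2d}}\Big).
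\end{equation}
Classically $r_3<0.52$ and $r_4<0.24$ (\cite{Mont}), and $r_d$ decreases with $d$ by Jensen's inequality. So the right-hand side is at least $0.03$ for $d=3$ and at least $0.16$ for $d\geq 4$.

Next, let $g=\Mon_L-\frac{\theta_L}{2d}\ind_{\rm odd}$. Its Fourier transform vanishes at $0$ and $\underline\pi$, and elsewhere $|\hat g|\leq(1-|D|)^{-1}$, by Lemma \ref{Lem:IR} at $k$ and at $k+\underline\pi$. This bound is integrable as $d\geq 3$. Hence the modes in a small enough fixed neighbourhood of $\{0,\underline\pi\}$ contribute at most $\eta/2$ to $g$, uniformly in $x$ and $L$. The other modes contribute a function whose $\ell^2(\T_L)$ norm is bounded in $L$. This proves the first inequality. The second follows from Lemma \ref{Lem:paths}, after adjusting $\eta$, because
$$\P_L(0\lra x)=\frac14\sum_{e\ni 0,\,e'\ni x}\P_L(e,e'\textrm{ lie on the same loop}).\qedhere$$
\end{proof}

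\subsection{Infinite volume limits}\label{ss:limits}

Let $\mu_0$ be a subsequential local limit of the measures on matchings of $\T_L$ with $z=1/L$, and let $\mu_1$ be a subsequential local limit for $z=0$. We shall eventually see that they coincide. Until then, $\P=\mu_0\otimes\mu_1$ and $\omega$ is the sum of the two samples.

Let $h_d$ be the topological entropy of the dimer model: the perfect matchings of $\Z^d$ have $\exp(h_dn^d+o(n^d))$ distinct restrictions to the edges which meet a cube of side $n$. A stationary random perfect matching has entropy per site at most $h_d$.

\begin{Lem}\label{Lem:limits}
The measures $\mu_0,\mu_1$ are translation invariant, supported on perfect matchings, and have entropy $h_d$ per site. The measure $\mu_0$ is weakly mixing, and
\begin{equation}\label{eq:thin}
\lim_{n\to\infty}n^{-d}\sum_{x\in B_n}\P(0\lra x)=0.
\end{equation}
\end{Lem}
\begin{proof}
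Among the restrictions to a cube of side $L/2$, keep those with the most frequent set of protruding dimers. They can be placed independently in the $2^d$ mirror images of the cube which tile $\T_L$. Hence $\log{\mc Z}_z\geq\log{\mc Z}_0\geq h_dV-o(V)$. For $z=1/L$, the entropy of the measure on $\T_L$ equals $\log{\mc Z}_z+\E(\#\textrm{monomers})\log L$, and it is $O(V)$. Thus the density of monomers tends to $0$, and for both values of $z$ the entropy is at least $h_dV-o(V)$. By subadditivity of entropy, the limits have entropy at least $h_d$ per site.

Now take $z=1/L$, so that $\hat G(0)\leq 2L^2=o(V)$. With $\chi_n(k)=|B_n|^{-1}\sum_{x\in B_n}e^{ik\cdot x}$, Lemma \ref{Lem:IR} gives
\begin{equation}\label{eq:Gsmall}
\limsup_L|B_n|^{-2}\sum_{x,y\in B_n}G(y-x)\leq\int\frac{|\chi_n|^2}{1-D}\ \underset{n\to\infty}{\longrightarrow}\ 0.
\end{equation}
Let $\gamma$ be a simple path from $0$ to an odd site $x$ not adjacent to $0$, and let $\gamma^\circ$ be $\gamma$ without its endpoints. The probability that the first, third, \dots, last edges of $\gamma$ are dimers is $\langle\sigma_\gamma\rangle$; for the remaining edges it is $\langle\sigma_{\gamma^\circ}\rangle$. So $0$ and $x$ are connected in the symmetric difference of two independent samples with probability at most
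$$2\sum_\gamma\langle\sigma_\gamma\rangle\langle\sigma_{\gamma^\circ}\rangle\leq C\sum_{|y-x|\leq 2}G(y).$$
An even site which is connected to $0$ has an odd neighbour with the same property. The covariance of two local functions is bounded by a constant times the probability that their supports are connected in this sense: as in Lemma \ref{Lem:paths}, exchange the samples on the components which meet the first support. Since $G\geq 0$, \eqref{eq:Gsmall} shows that the absolute values of covariances under $\mu_0$ tend to zero in the Ces\`aro sense. This is weak mixing.

Finally, let $\mu_i(\gamma)$ be the probability under $\mu_i$ that the first, third, \dots, last edges of $\gamma$ are dimers. For odd $x$ set $G_i(x)=\sum_{\gamma:0\to x}\mu_i(\gamma)^2$. By Fatou's lemma, $G_1\leq 1$ and the averages of $G_0$ over $B_n$ tend to $0$. By the Cauchy-Schwarz inequality,
$$\P(0\lra x)\leq\sum_\gamma\big(\mu_0(\gamma)\mu_1(\gamma^\circ)+\mu_1(\gamma)\mu_0(\gamma^\circ)\big)\leq C\Big(\sum_{y\textrm{ odd},\,|y-x|\leq2}G_0(y)\Big)^{1/2},$$
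and \eqref{eq:thin} follows.
\end{proof}

\section{Surgery}\label{sec:surgery}

Since every vertex has to be covered, a 2-factor cannot in general be modified as one likes. We show here that typical ones are flexible enough.

\subsection{Regular configurations}

Let $\Gamma=(2\Z)^d$. By \eqref{eq:thin}, we can fix a sequence $R_j\to\infty$ such that
\begin{equation}\label{eq:Rj}
\sum_jR_j^{-d}\sum_{x\in B_{jR_j}}\P(0\lra x)<\infty.
\end{equation}
A set $A\subset\Z^d$ is {\em thin} if $|A\cap B_{aR_j}|=o(R_j^d)$ for every integer $a$. A matching $\mfm$ is {\em regular} if there are $\Gamma$-periodic weights $p_e>0$, summing to $1$ around each vertex, such that $J_e=\ind_{e\in\mfm}-p_e$ satisfies
\begin{equation}\label{eq:regular}
R_j^{-d}\sum_{b\textrm{ black}}\psi(b/R_j)\,J_{(b,b+v)}\longrightarrow 0
\end{equation}
for all $\psi\in C_c(\R^d)$ and $v\in\{\pm\be_1,\dots,\pm\be_d\}$. This is unaffected by changes on a thin set. A 2-factor is {\em regular} if it is the sum of two regular perfect matchings, each of its lines is thin, and it has either no line or infinitely many.

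\begin{Lem}\label{Lem:regular}
Under $\P$, the 2-factor $\omega$ is almost surely regular.
\end{Lem}
\begin{proof}
Lines are thin by \eqref{eq:Rj}. If there is a line, then by the ergodic theorem the lines together have positive density, so there are infinitely many.

Orient the loops and lines of $\omega$ by independent fair coins. By the ergodic theorem, each of the two resulting matchings satisfies \eqref{eq:regular}, where $p_e$ is the frequency of dimers among the $\Gamma$-translates of $e$. By \eqref{eq:thin}, the conditional variance given $\omega$ of the corresponding average over $B_n$ tends to $0$ in mean. Hence $p_e$ is half of the average of $\omega$ over these translates. The sample of $\mu_0$ alone contributes $\frac1{2d}$ to this average, by weak mixing. Thus $p_e\geq\frac1{4d}$.
\end{proof}

\subsection{Removing monomers}

\begin{Lem}\label{Lem:repair}
Let $K'\subset\Z^d$ be a finite set whose intersection with each column $x+\Z\be_d$ is an interval, possibly empty. Let $\mfm$ be a regular matching of $\Z^d\setminus K'$ with finitely many monomers, as many black as white. Then some perfect matching of $\Z^d\setminus K'$ differs from $\mfm$ on finitely many edges.
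\end{Lem}
\begin{proof}
In $\Z^d\setminus K'$, draw an arrow from black to white along every edge, and from white to black along every dimer. A simple directed path from a black monomer to a white one is alternating, and switching $\mfm$ along it removes two monomers. By induction it is enough to find such a path. Suppose that there is none. Let $S$ be the set of vertices which can be reached from a given black monomer, and $S'$ the set of vertices from which a given white monomer can be reached. These sets are disjoint. Constants below may depend on $\mfm$ and $K'$.

{\bf Step 1.} Except for the initial monomer, every vertex of $S$ is matched to a vertex of $S$. All the neighbours in $\Z^d\setminus K'$ of a black vertex of $S$ are in $S$. If $S$ were finite, its black vertices would therefore outnumber their neighbours. This is impossible, because $\Z^d\setminus K'$ is a union of columns and half-columns, and so has a perfect matching. Thus $S$ is infinite, and it is connected.

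Let $\partial S$ be the set of edges of $\Z^d$ with exactly one endpoint in $S$. None of them is a dimer and, with finitely many exceptions, the endpoint in $S$ is white. Moreover $\sum_{e\ni x}J_e=0$ for all but finitely many $x$. Multiply this sum by $q_x\varphi(x)$, where $\varphi\geq 0$ has finite support, and add over $x\in S$. As $\min_ep_e>0$, we obtain
\begin{equation}\label{eq:flux}
\sum_{(xy)\in\partial S,\ x\in S}\varphi(x)\leq C\Big|\sum_{(bw):\ b,w\in S}(\varphi(w)-\varphi(b))J_{(bw)}\Big|+C\|\varphi\|_\infty.
\end{equation}

{\bf Step 2.} Set $s(r)=|S\cap B_r|$. For large $r$ we have $s(r)-s(r-1)\geq 1$. Taking $\varphi=\ind_{B_r}$ in \eqref{eq:flux}, we get
$$|\partial(S\cap B_r)|\leq C(s(r)-s(r-1)).$$
On the one hand this is $O(r^{d-1})$. On the other hand the left-hand side is at least $c\,s(r)^{1-1/d}$, by the isoperimetric inequality. Hence $s(r)^{1/d}-s(r-1)^{1/d}$ is bounded below, and $s(r)\geq cr^d$ for large $r$.

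{\bf Step 3.} Identify $S$ with a union of unit cubes. The sets $S/R_j$ have locally bounded perimeter, uniformly in $j$. Along a subsequence, their indicators converge in $L^1_{\rm loc}$ to the indicator of a set $A\subset\R^d$, which has positive measure by Step 2. Take $\varphi=\psi(\cdot/R_j)$ in \eqref{eq:flux}, with $\psi\geq 0$ smooth and compactly supported. The sum on the right-hand side is
$$R_j^{-1}\sum_v\sum_{b\textrm{ black}}\ind_S(b)\,\partial_v\psi(b/R_j)\,J_{(b,b+v)}+O(R_j^{d-2}).$$
Approximating $\ind_A\partial_v\psi$ in $L^1$ by continuous functions and using \eqref{eq:regular}, we see that this is $o(R_j^{d-1})$. By lower semicontinuity, $A$ has perimeter zero, so that $A=\R^d$ up to a null set.

With the colours exchanged, the same argument shows that $S'/R_j$ converges to $\R^d$ along a further subsequence. This contradicts $S\cap S'=\emptyset$.
\end{proof}

\subsection{Hubs}

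We need a box in which paths can be reconnected in every possible way, including between two vertices of the same colour. The direction $\be_d$ is thought of as vertical.

\begin{Lem}\label{Lem:fillings}
For each $k\geq 1$ there are a cube $K$ of even side and vertices $u_1,\dots,u_{2k}$ on its top face, $k$ of each colour, with the following property. For every pairing $\pi$ of $\{1,\dots,2k\}$, the cube can be partitioned into doubled edges and $k$ paths which join the $u_i$'s according to $\pi$.
\end{Lem}
\begin{proof}
Divide a cube of side $8k$ into blocks of side $2$. In a block, any two vertices of opposite colours are joined by a Hamiltonian path (an induction on $d$, see \cite{Hav}). Each face of a block contains both colours. Hence, in a {\em chain} of distinct successively adjacent blocks, a vertex of the first block is joined by a Hamiltonian path to any vertex of the other colour in the last block.

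Let $Q_1,Q_1',\dots,Q_{2k},Q_{2k}'$ be the successive blocks of a row in direction $\be_1$, in the top layer, with minimal second coordinate. Any family of disjoint pairs among these blocks can be joined by disjoint chains: for the $j$-th pair, go down $j$ layers, take one step in direction $\be_2$, move parallel to $\be_1$, step back and go up. Choose $u_i$ in the top face of $Q_i$, with $u_i+\be_1\in Q_i'$. Its second coordinate is still free, and we use it to give $u_i$ the required colour.

If $\pi$ pairs $i$ with $j$ and the colours of $u_i,u_j$ differ, use a Hamiltonian path of a chain from $Q_i$ to $Q_j$. If the colours agree, step from $u_i$ to $u_i+\be_1$ and use a chain from $Q_i'$ to $Q_j$; this leaves $Q_i\setminus\{u_i\}$ uncovered. There are as many black-black pairs as white-white pairs, so these leftover blocks can be grouped into pairs $Q_i,Q_{i'}$ with $u_i,u_{i'}$ of opposite colours. Join them by a chain, take a Hamiltonian path from $u_i$ to $u_{i'}$ and delete its endpoints. What remains has an even number of vertices and can be covered by doubled edges. So can the unused blocks.
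\end{proof}

For each $k$ we fix $K$, and one such {\em filling} $\omega_\pi$ for each $\pi$. Let $y_i=u_i+\be_d$. A 2-factor has a {\em hub} of order $k$ if its restriction to $K$ is one of the $\omega_\pi$'s and the only edges by which it leaves $K$ are the $(u_iy_i)$. The $i$-th {\em leg} is the path which starts with $(u_iy_i)$, followed until it returns to $K$, if it ever does. The filling of a hub can be replaced by any other.

A {\em finite modification} of $\omega$ is a 2-factor which differs from $\omega$ on finitely many edges. An {\em end} of $\omega$ is a half-line of $\omega$, considered up to finite initial segments. A finite modification has the same ends as $\omega$, but its lines may pair them differently. Two ends are {\em linkable} if they are the two ends of a line in some finite modification.

\begin{Prop}\label{Prop:surgery}
Let $\omega$ be a regular 2-factor which has lines.
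\begin{enumerate}
\item For each $k$, some finite modification of $\omega$ has a hub of order $k$ all of whose legs are infinite.
\item If a function $u$ on the ends satisfies $u(a)=u(a')$ for all linkable $a,a'$, it is constant.
\item If a real function $u$ on the ends satisfies $u(a)=-u(a')$ for all linkable $a,a'$, it vanishes.
\end{enumerate}
\end{Prop}
\begin{proof}
1. Orient $\omega$ according to a decomposition into two regular matchings. Choose distinct lines $C_1,\dots,C_k$, delete one edge from each, and direct the resulting $2k$ half-lines towards infinity. This defines two matchings: $\mfm$, whose monomers are $k$ white vertices, and $\mfm'$, whose monomers are $k$ black vertices. They are regular because lines are thin.

Let $K'$ be the union of $K$ and the $k$ white $y_i$'s, and discard the dimers of $\mfm$ which meet $K'$. Since $K'$ has an excess of $k$ white vertices, the resulting matching of $\Z^d\setminus K'$ has as many black as white monomers. By Lemma \ref{Lem:repair}, a finite change makes it perfect. Do the same for $\mfm'$, with the black $y_i$'s.

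In the sum of the two new matchings, each $y_i$ has one outgoing edge and no incoming edge, and each other vertex outside $K$ has one of each. So the path issued from $y_i$ is infinite. Adding the edges $(u_iy_i)$ and a filling, we obtain the required modification. Note that the ends of its legs are pairwise linkable.

2. The function $u$ takes a single value on each line of $\omega$. Suppose that it takes different values on $C_1$ and $C_2$, and perform the construction above with $k=2$. Let $W$ be a box containing all the changes. Consider the finitely many ends of lines which meet $W$ and carry the same value as $C_1$. Count those which are directed towards infinity, minus those which are directed away from infinity. Once $C_1$ and $C_2$ have been cut and redirected, $C_1$ contributes $2$ and the other lines contribute $0$. The subsequent changes do not affect the direction of any end. In the final configuration, a line which avoids $K$ contributes $0$, by the assumption on $u$, and a leg with the value in question contributes $1$. So exactly two of the four legs have this value. This is impossible, as their ends are pairwise linkable.

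3. By 2., $|u|$ is constant. Two of the four legs of a hub of order $2$ then have the same value of $u$. They are linkable, so this value is $0$.
\end{proof}

\section{Infinite lines}\label{sec:lines}

In this section $\omega$ is the sum of the two samples under $\P=\mu_0\otimes\mu_1$, and invariance refers to translations by $\Gamma$. We consider, on a possibly larger probability space, a random {\em labelling} of the lines which is jointly invariant with $\omega$. By this we mean either an assignment of an element of a fixed finite set to each line, or an orientation of each line. In both cases the label of a line is recorded by symbols on its edges, any one of which determines the others.

A reconnection of two lines with different labels does not produce a labelling. To get around this, we {\em reveal} each line with probability $\frac12$, independently of everything else, and let $\xi$ be the family of revealed lines with their labels. For a finite set $W$, let $\xi^W$ be obtained from $\xi$ by removing the lines which meet $W$.

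\subsection{Finite modifications}

\begin{Lem}\label{Lem:modif}
Let ${\mc P}$ be a measurable property which $(\omega,\xi)$ has almost surely. Then almost surely, for every box $W$ and every 2-factor $\omega'$ which differs from $\omega$ only on edges inside $W$, the pair $(\omega',\xi^W)$ has the property ${\mc P}$.
\end{Lem}
\begin{proof}
A {\em decorated configuration} consists of a 2-factor, a family of revealed lines with their labels, and a {\em type} in $\{1,2\}$ for each loop and each unrevealed line. We encode it by symbols on the edges.

{\bf Step 1.} Consider a random decorated configuration, invariant under a finite index subgroup of $\Gamma$. Orient each loop according to its type, with a fixed $\Gamma$-invariant convention, and orient the lines by fair coins. In a cube of side $n$, the decorated configuration and the resulting pair of perfect matchings determine each other, up to the data carried by the $O(n^{d-1})$ pieces of paths which reach the boundary. So they have the same entropy per site, and it is at most $2h_d$.

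Let $\eta$ be obtained from $(\omega,\xi)$ by choosing independent uniform types. The corresponding pair of matchings is a uniform orientation of $\omega$. Its entropy per site is at least that of any other invariant orientation of $\omega$, and in particular that of $\mu_0\otimes\mu_1$. By Lemma \ref{Lem:limits}, $\eta$ therefore has entropy $2h_d$, the largest possible value.

{\bf Step 2.} Fix a box $W$, and say that it is {\em free} if no revealed line meets it. This can be read on the edges which leave $W$. If $W$ is free, let $Y$ be the restriction of $\eta$ to the edges inside $W$, and let ${\mc F}$ be the set of all patterns without revealed edges which are compatible, in degrees and types, with the edges leaving $W$. Otherwise let $Y$ be a dummy symbol and ${\mc F}=\{Y\}$. We claim that $Y$ is uniform on ${\mc F}$, given $\eta$ on the edges not inside $W$.

If not, then for some $n$ and $c>0$, the conditional entropy of $Y$ given these edges in $B_n$ is at most $\E\log|{\mc F}|-c$. Take an even $N$ much larger than $n$. In all the translates of $W$ by $N\Z^d$, resample $Y$ independently and uniformly. The result is again a decorated configuration, since revealed lines are untouched and the constancy of types is a local constraint. The edges which are not resampled keep their law, and the conditional entropy of the others increases by at least $c$ per box. The entropy per site thus exceeds $2h_d$, contradicting Step 1.

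{\bf Step 3.} There are countably many choices for $W$ and for the patterns $\alpha,\alpha'$ of $\omega,\omega'$ inside $W$; fix one. Suppose that, with positive probability, $\omega$ has pattern $\alpha$ and $(\omega',\xi^W)$ violates ${\mc P}$. Only finitely many components meet $W$. So, still with positive probability, this happens while $W$ is free and all the loops and lines meeting $W$ have type $1$. The pattern $\alpha'$, with type $1$ everywhere, then belongs to ${\mc F}$. By Step 2, $(\omega,\xi)$ violates ${\mc P}$ with positive probability, a contradiction.
\end{proof}

\subsection{Averages along lines}

A function of the configuration and of marked vertices, edges or ends is {\em covariant} if it is unchanged when all of these are translated by the same element of $\Gamma$. For a covariant function $\phi$ of a directed edge on a line, set
$$\E^\bullet(\phi)=\E\sum_{\vec e}\phi(\vec e),$$
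where the sum is over such edges with tail in $\{0,1\}^d$. By the mass transport principle, any covariant bijection of the marked objects preserves this finite measure. This applies to the map $\vec e=\vec e_0\mapsto\vec e_1$ which advances by one step along the line. By Birkhoff's theorem, for bounded $\phi$ the limit
$$\bar\phi(\vec e)=\lim_{n\to\infty}\frac1n\sum_{t=0}^{n-1}\phi(\vec e_t)$$
exists almost surely and equals the corresponding backward limit. It depends only on the end $a$ towards which $\vec e$ points, and we also write it $\bar\phi(a)$. Let $\bar a$ denote the other end of the same line. Then
\begin{align}
\bar\phi(\bar a)&=\pm\bar\phi(a)&&\textrm{if reversing $\vec e$ multiplies $\phi$ by $\pm1$},\label{eq:twoends}\\
\E^\bullet(Y\phi)&=\E^\bullet(Y\bar\phi)&&\textrm{if $Y$ is bounded, covariant, and $Y(\vec e_1)=Y(\vec e_0)$.}\label{eq:proj}
\end{align}

\paragraph{Contacts between lines.\\}

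We first rule out the possibility that two lines travel together. Fix $v\in\Z^d$. For two half-lines $(x_t)_{t\geq0}$ and $\gamma$, with ends $a$ and $c$, consider the frequency of the times $t$ at which $x_t+v\in\gamma$. To make it exist, we choose the averaging procedure as follows. The averages over $t<n$, for all $v$ and all pairs of initial directed edges, form countably many bounded sequences of random variables. By weak compactness in $L^2$ and Mazur's lemma, there are probability measures $\lambda_j$ on $\N$, each a convex combination of uniform laws on sets $\{0,\dots,n-1\}$ with $n\geq j$, such that all the limits
$$f_v(a,c)=\lim_{j\to\infty}\sum_t\lambda_j(t)\ind_{x_t+v\in\gamma}$$
exist almost surely. They depend only on the ends, so they are the same in all finite modifications of $\omega$. Clearly $\sum_cf_v(a,c)\leq 1$.

\begin{Lem}\label{Lem:contacts}
Almost surely, $f_v(a,c)=0$ for all $v$ and all distinct ends $a,c$.
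\end{Lem}
\begin{proof}
We write $f=f_v$, and first show that almost surely
\begin{equation}\label{eq:fsym}
f(a,c)=f(\bar a,\bar c)\quad\textrm{for all ends }a,c.
\end{equation}
Consider the triples $(x,a,c)$ such that $x$ is on the line of $a$ and $x+v$ is on the line of $c$. Let $\E'$ denote the expected sum over those with $x\in\{0,1\}^d$. Let $x_t$ be the vertex $t$ steps from $x$ towards $a$, and $A_t$ the set of triples such that $x_t+v$ lies on the half-line from $x+v$ to $c$. The map $(x,a,c)\mapsto(x_t,\bar a,\bar c)$ is a covariant involution of $A_t$. Hence $g=f(a,c)-f(\bar a,\bar c)$ satisfies $\E'(g\ind_{A_t})=0$. Averaging over $t$ gives $\E'(gf(a,c))=0$. The involution $(x,a,c)\mapsto(x,\bar a,\bar c)$ then gives $\E'(gf(\bar a,\bar c))=0$, so that $\E'(g^2)=0$. If a pair $(a,c)$ occurs in no triple, both sides of \eqref{eq:fsym} vanish. This proves \eqref{eq:fsym}.

By Lemma \ref{Lem:modif}, \eqref{eq:fsym} also holds for the pairing of ends in every finite modification of $\omega$. Hence $u(c)=\sup_{a\neq c}f(a,c)$ takes equal values on linkable ends, and by Proposition \ref{Prop:surgery} it is a constant $\eps$. Suppose that $\eps>0$, and take a modification with a hub of order $k$ and infinite legs. Let $c$ be the end of a leg, and choose $a\neq c$ with $f(a,c)>\eps/2$. If $a$ is not the end of a leg, its partner $\bar a$ does not depend on the filling. If it is, we only use fillings which pair it with one fixed leg $\bar a\neq c$. In both cases $c$ can be paired with any one of at least $2k-3$ legs $c'$, and \eqref{eq:fsym} gives $f(\bar a,c')>\eps/2$ for each of them. For large $k$ this contradicts $\sum_{c'}f(\bar a,c')\leq 1$.
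\end{proof}

\paragraph{Indistinguishability.\\}

Let $\xi^{\vec e}$ be $\xi$ without the line through $\vec e$. The next statement says that all lines see the same environment, including the labels of the other lines.

\begin{Prop}\label{Prop:indist}
Let $\phi$ be a bounded covariant function of $(\vec e,\omega,\xi^{\vec e})$. Almost surely, $\bar\phi(a)$ does not depend on the end $a$.
\end{Prop}
\begin{proof}
The map $\phi\mapsto\bar\phi$ is a contraction in $L^1(\E^\bullet)$, so we may assume that $\phi$ depends only on $\omega$ and $\xi^{\vec e}$ within a bounded distance of $\vec e$. By linearity, we may also assume that reversing $\vec e$ multiplies $\phi$ by a fixed sign $\pm1$.

Let $\omega'$ be a modification of $\omega$ inside a box $W$, and let $a$ be an end of a line $C$ of $\omega$ which meets $W$. Compare the averages of $\phi$ towards $a$ in $(\omega,\xi)$ and in $(\omega',\xi^W)$. Far from $W$, their terms can differ only near one of the finitely many lines of $\omega$, other than $C$, which meet $W$. By Lemma \ref{Lem:contacts}, the $\lambda_j$-measure of these terms tends to $0$. Both Ces\`aro limits exist, by Lemma \ref{Lem:modif}, and they can be computed with the $\lambda_j$'s. So they are equal.

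By Lemma \ref{Lem:modif} again, \eqref{eq:twoends} holds in $(\omega',\xi^W)$. Hence $\bar\phi(a')=\pm\bar\phi(a)$ whenever $a,a'$ are the ends of a line of $\omega'$ which meets $W$. The other lines of $\omega'$ are lines of $\omega$. The relation thus holds for all linkable ends, and Proposition \ref{Prop:surgery} concludes.
\end{proof}

\subsection{Invariant labellings}

For labels in a finite set, and if there are lines, let $\rho(s)$ be the density of the vertices on lines with label $s$, divided by the density of all vertices on lines. This defines a random probability measure $\rho$ on labels.

\begin{Thm}\label{Thm:labels}
Consider a labelling of the lines which is jointly invariant with $\omega$.
\begin{enumerate}
\item If the labels belong to a finite set, then given $(\omega,\rho)$ they are independent with law $\rho$.
\item If the labels are orientations, then given $\omega$ they are independent and uniform.
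\end{enumerate}
\end{Thm}
\begin{proof}
1. Let $A$ be the event that given vertices $x_1,\dots,x_k$ lie on distinct lines, with labels $s_1,\dots,s_k$. By induction on $k$, it is enough to show that
\begin{equation}\label{eq:goal}
\E\Big(F(\omega)H(\rho)\ind_A\,\big(g_1(s_1)-\rho(g_1)\big)\prod_{i\geq2}g_i(s_i)\Big)=0
\end{equation}
for all bounded functions $F,H,g_1,\dots,g_k$. When $\vec e$ has tail $x_1$, set
$$\phi(\vec e)=F(\omega)\ind_A\prod_{i\geq 2}g_i(s_i)\ind_{\{\textrm{the line of $x_i$ is revealed}\}}.$$
Extend $\phi$ by covariance, and by zero when the tail is not in $x_1+\Gamma$. This is a function of $(\vec e,\omega,\xi^{\vec e})$. Let $Y(\vec e)=H(\rho)(g_1(s)-\rho(g_1))$, where $s$ is the label of the line of $\vec e$. The left-hand side of \eqref{eq:goal} is $2^{k-2}\E^\bullet(Y\phi)$, which equals $2^{k-2}\E^\bullet(Y\bar\phi)$ by \eqref{eq:proj}. By Proposition \ref{Prop:indist}, $\bar\phi$ is a translation invariant random variable, and so is $\rho$. The ergodic theorem for $\Gamma$ then allows us to replace $g_1(s)$ with its spatial average over lines, which is $\rho(g_1)$. This proves \eqref{eq:goal}.

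2. Let $s(\vec e)=\pm1$ according to whether $\vec e$ agrees with the orientation of its line. Let $A$ be the event that given directed edges $\vec e^{\,1},\dots,\vec e^{\,k}$ lie on distinct lines. Define $\phi$ as above on the $\Gamma$-translates of $\vec e^{\,1}$, with $s(\vec e^{\,i})$ in place of $g_i(s_i)$. Then
$$\E\Big(F(\omega)\ind_A\prod_{i=1}^ks(\vec e^{\,i})\Big)=2^{k-1}\E^\bullet(s\phi)=2^{k-1}\E^\bullet(s\bar\phi)=0,$$
because the two directed edges with a given tail have opposite values of $s$ and the same value of $\bar\phi$.
\end{proof}

\begin{Cor}\label{Cor:limit}
The uniform perfect matching of $\T_L$ converges locally in law to a weakly mixing measure $\mu$. Under $\mu\otimes\mu$, the vertices on lines have almost surely a deterministic density $\theta>0$.
\end{Cor}
\begin{proof}
The samples of $\mu_0$ and $\mu_1$ define an invariant orientation of $\omega$. Given $\omega$, its restriction to the lines is uniform, by Theorem \ref{Thm:labels}. Its law is also invariant under the reversal of any one loop, since switching a matching along an alternating cycle preserves the weights on the torus. So the whole orientation is uniform. Reversing all the components exchanges the two samples, hence $\mu_0=\mu_1$. As $\mu_1$ was an arbitrary subsequential limit, this proves convergence to $\mu=\mu_0$.

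Weak mixing implies that $\mu\otimes\mu$ is ergodic, so the density is deterministic. Finally, the loop through $0$ in $\T_L$ is longer than $n$ with probability at least $V^{-1}\sum_x\P_L(0\lra x)-n/V$. Proposition \ref{Prop:LRO} gives $\theta\geq\liminf_L\theta_L^2/2>0$.
\end{proof}

\section{Macroscopic loops on the torus}\label{sec:torus}

From now on $\P=\mu\otimes\mu$. We return to the torus, where a set of loops induces a labelling of the lines in the local limit.

\subsection{Densities}

We first check that the local density of a loop reflects its total length.

\begin{Lem}\label{Lem:spread}
We have
$$\lim_{n\to\infty}\limsup_{L\to\infty}\ \E_L\sum_i\Big(\frac{|\ell_i\cap B_n|}{|B_n|}-X_i\Big)^2=0.$$
\end{Lem}
\begin{proof}
Expanding the square and using translation invariance, we find that the expectation equals
$$|B_n|^{-2}\sum_{x,y\in B_n}\P_L(x\lra y)-V^{-1}\sum_{x\in\T_L}\P_L(0\lra x).$$
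By Proposition \ref{Prop:LRO}, both averages are close to $\theta_L^2/2$.
\end{proof}

\subsection{Loops through a hub}

Fix $k$. Let $H_n$ be the event that there is a hub of order $k$ all of whose legs have length at least $n$. This is a local event, which makes sense on $\T_L$ for large $L$. In $\Z^d$, let $H_\infty=\bigcap_nH_n$. By Proposition \ref{Prop:surgery} and Lemma \ref{Lem:modif},
\begin{equation}\label{eq:hubpos}
\P(H_\infty)>0.
\end{equation}
On the torus, and on $H_n$, let $Y_i$ be the fraction of the $k$ paths of the filling which belong to $\ell_i$. Let $Y^\downarrow$ be the decreasing rearrangement of $(Y_i)$.

\begin{Lem}\label{Lem:ewens}
Under $\P_L(\,\cdot\,|H_n)$, the sequence $kY^\downarrow$ has the law of the ordered cycle lengths of a uniform permutation of $k$ objects.
\end{Lem}
\begin{proof}
Condition on the configuration outside $K$. Its legs define a pairing $\pi'$ of $\{1,\dots,2k\}$. All the fillings are compatible with $H_n$, and they contain no loop. By \eqref{eq:weight}, the filling $\omega_\pi$ has conditional probability proportional to $2^{c}$, where $c$ is the number of cycles of $\pi\cup\pi'$.

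The stabiliser of $\pi'$ in the symmetric group has order $2^kk!$, and acts transitively on the pairings $\pi$ for which $\pi\cup\pi'$ has $c_j$ cycles of length $2j$ for each $j$. The number of these pairings is therefore $2^kk!/\prod_j(2j)^{c_j}c_j!$. After multiplication by $2^{\sum_jc_j}$, this is proportional to $k!/\prod_jj^{c_j}c_j!$, the number of permutations with $c_j$ cycles of length $j$.
\end{proof}

\begin{Lem}\label{Lem:sample}
Every sequence of values of $L$ tending to infinity has a subsequence along which
$$\limsup_{n\to\infty}\limsup_{L\to\infty}\ \E_L\Big(\sum_i\Big(Y_i-\frac{X_i}\theta\Big)^2\,\Big|\,H_n\Big)\leq\frac1k.$$
\end{Lem}
\begin{proof}
Give the loops independent uniform signs $\eps_i$. Let $\eps(x)$ be the sign of the loop through $x$, with $\eps(x)=0$ on doubled edges. Set
$$m=\sum_i\eps_iX_i,\qquad S=\frac1{2k}\sum_{j=1}^{2k}\eps(u_j).$$
On $H_n$ we have $S=\sum_i\eps_iY_i$, so the expectation in the statement equals $\E_L((S-m/\theta)^2|H_n)$.

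Pass to a subsequence along which $(\omega,\eps,m)$ converges locally in law. The limit is translation invariant, $\omega$ is distributed as under $\P$, and $\eps$ is constant on each component. Averaging over the signs in Lemma \ref{Lem:spread}, we see that in the limit the average of $\eps$ over $B_n$ tends to $m$ in $L^2$. Given $\omega$, the signs of the finite loops are independent and uniform, so by \eqref{eq:thin} they do not contribute to this average. Hence the mean sign of the lines is $m/\theta$. By Theorem \ref{Thm:labels}, given $(\omega,m)$ the signs of the lines are independent with mean $m/\theta$.

On $H_\infty$, the $k$ paths of the filling lie on distinct lines, and $S$ is the average of their signs. Thus $\E((S-m/\theta)^2|H_\infty)\leq 1/k$. Since $S$ and $H_n$ are local, the result follows from \eqref{eq:hubpos} on letting $L\to\infty$ and then $n\to\infty$.
\end{proof}

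\subsection{Conclusion}

\begin{Thm}\label{Thm:PD}
Let $d\geq 3$, and let $\theta>0$ be the density of lines under $\mu\otimes\mu$. The following hold as $L\to\infty$ through even integers.
\begin{enumerate}
\item The sequence $\big(|\ell_i|/(\theta L^d)\big)_{i\geq 1}$ converges in law to $\PD(1)$.
\item If $\ell(0)$ is the component of the origin, then
$$\lim_{n\to\infty}\limsup_{L\to\infty}\P_L\big(n<|\ell(0)|\leq L^d/n\big)=0.$$
\item The configuration $\omega$, together with the sets $\ell_i$ and the numbers $X_i$, converges locally in law. In the limit, $\omega$ is the sum of two independent samples of $\mu$ and is independent of $(X_i)$. Given these, each line is assigned to $\ell_i$ with probability $X_i/\theta$, independently of the other lines.
\item The average of $\Mon_L$ over odd sites converges to $\frac\theta{2d}$.
\end{enumerate}
\end{Thm}
\begin{proof}
1. Consider a subsequence along which $(\omega,(X_i))$ converges in law, and let $\nu$ be the limiting law of $(X_i/\theta)$. In the limit, $(X_i)$ is a translation invariant random variable and $\omega$ is ergodic, so they are independent. Hence the law of $(X_i/\theta)$ under $\P_L(\,\cdot\,|H_n)$ also converges to $\nu$, for all $k$ and $n$.

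Let $\nu_k$ be the law of the ordered cycle lengths of a uniform permutation of $k$ objects, divided by $k$. Decreasing rearrangement does not increase $\ell^2$ distances. Lemmas \ref{Lem:ewens} and \ref{Lem:sample} therefore show that the quadratic Wasserstein distance between $\nu$ and $\nu_k$ is at most $k^{-1/2}$. Letting $k\to\infty$ gives $\nu=\PD(1)$.

2. The probability equals $\P_L(|\ell(0)|>n)-\E_L\sum_iX_i\ind_{X_i>1/n}$. As $L\to\infty$ and then $n\to\infty$, the first term tends to $\theta$ by Corollary \ref{Cor:limit}. So does the second, by 1., since the entries of $\PD(1)$ add up to $1$.

3. Fix $I$ and take a subsequential local limit. Label a line by $i$ if it belongs to $\ell_i$ with $i\leq I$, and by $*$ otherwise. By 1., the limit of $\ell_i$ is a union of lines, and by Lemma \ref{Lem:spread} it has density $X_i$. So $\rho(i)=X_i/\theta$. Theorem \ref{Thm:labels}, with the independence noted in 1., identifies the limit.

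4. By Proposition \ref{Prop:LRO},
$$\frac{\theta_L^2}2=V^{-1}\sum_x\P_L(0\lra x)+o(1)=\E_L\sum_iX_i^2+o(1).$$
By 1., the right-hand side converges to $\theta^2/2$.
\end{proof}

{\bf Remark.} Since $\theta_L\to\theta$, the inequality \eqref{eq:LRO} is an explicit lower bound for $\theta$. A vertex lies on a doubled edge with probability $\frac1{2d}$, so that $\theta\leq 1-\frac1{2d}$; this is also the value which the Bethe approximation gives for $\lim\theta_L$. For $d\geq 4$ it is smaller than the constant $1-r_d/2$ which has been quoted from \cite{Tag} as a lower bound for $\liminf\theta_L$. No result of \cite{Tag} is used above, long range order being proved in Proposition \ref{Prop:LRO}.

\end{document}
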